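\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{pg}[theorem]{}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}
\newcommand{\bP}{\mathbf P}
\newcommand{\bG}{\mathbf G}
\newcommand{\bF}{\mathbf F}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\rH}{\mathrm H}
\newcommand{\rd}{\mathrm d}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Brhat}{\widehat{\mathrm{Br}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Tr}{Tr}

\title{On entire curves in supersingular K3 surfaces}
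\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a K3 surface over an algebraically closed field $k$ of positive characteristic is supersingular if and only if it contains a Zariski dense rigid analytic entire curve over $k((t))$. This is an analytic form of Artin's unirationality conjecture. It includes the generic case of Artin invariant $10$, in which the conjecture itself is open.
\end{abstract}

\maketitle

\section{Introduction}

In characteristic $0$ the rational curves on a K3 surface cannot move, because a moving family would pull the symplectic form back to a nonzero $2$-form on a ruled surface. In characteristic $p$ a family of curves can sweep out a surface inseparably, and some K3 surfaces are even unirational \cite{Sh74}. Such a surface is \emph{supersingular}: its formal Brauer group has infinite height, or equivalently its Picard number is $22$. Artin \cite{Ar}, Rudakov, Shafarevich and Shioda conjectured that, conversely, every supersingular K3 surface is unirational.

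The Picard lattice of a supersingular K3 surface has discriminant $-p^{2\sigma_0}$, where $1\leq\sigma_0\leq 10$ is the \emph{Artin invariant}. The surfaces with a given Artin invariant have $\sigma_0-1$ moduli. The conjecture was proved by Rudakov and Shafarevich for $p=2$ \cite{RS78}, by Shioda for Kummer surfaces \cite{Sh77}, and in further cases for $p=3$ and $p=5$ \cite{RS78,PS}. An argument for $p\geq5$ was proposed by Liedtke \cite{Li}, but Bragg and Lieblich disproved one of its steps \cite{BL22}. Recently Zou proved the conjecture for $\sigma_0\leq 9$, and for some special surfaces with $\sigma_0=10$ \cite{Zou}. On the general supersingular K3 surface in odd characteristic, no moving family of rational curves is known.

Curves are known to detect supersingularity in other ways for every Artin invariant. For instance, Bragg showed that a K3 surface is supersingular exactly when its symplectic form has a primitive with logarithmic poles along some curve \cite{Br}. In this paper we show that curves of genus zero also detect it, if they are allowed one essential singularity.

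Throughout, $k$ is an algebraically closed field of characteristic $p>0$. We put $R=k[[t]]$ and $K=k((t))$, with the $t$-adic absolute value. Let $X$ be a smooth projective surface over $k$. An \emph{entire curve} in $X$ is a nonconstant morphism of rigid analytic spaces
\[
   f:\bA^{1,\an}_K\to X_K^{\an}.
\]
We say that $f$ is \emph{moving} if its image is not contained in a curve defined over $k$, and \emph{Zariski dense} if its image is not contained in a curve defined over $K$. Thus $X$ is uniruled if and only if it has a moving entire curve which is algebraic. If $X$ is unirational then it has a Zariski dense entire curve, namely the image of the graph of a transcendental entire function. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $X$ be a K3 surface over $k$.
\begin{enumerate}
\item If $X$ has finite height, then every entire curve in $X$ is contained in a rational curve defined over $k$.
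\item If $X$ is supersingular, of any Artin invariant, then $X$ contains a Zariski dense entire curve.
\end{enumerate}
\end{theorem}

Where unirationality is known we use it to deduce (2). The new content of (2) is the remaining case, which includes the general supersingular K3 surface in every odd characteristic. An entire curve over $K$ is a family of entire curves with parameter $t$, and the families that we construct fill out open sets.

\begin{theorem}\label{thm:cover}
Let $X$ be a supersingular K3 surface over $k$. Let $L\supset k$ be an algebraically closed field, complete for a nontrivial absolute value which is trivial on $k$. There is a point $y\in X(k)$ such that every point of $X(L)$ specializing to $y$ lies in the image of a nonconstant analytic map $\bA^{1,\an}_L\to X_L^{\an}$.
\end{theorem}

Both halves of Theorem \ref{thm:main} extend beyond K3 surfaces. The first rests on a general obstruction.

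\begin{theorem}\label{thm:obstruction}
If a smooth projective surface $X$ over $k$ contains a moving entire curve, then $\rH^2(X,W\cO_X)$ is killed by a power of $p$.
\end{theorem}

For the following elliptic surfaces, whose geometric genus is arbitrary, this is the only obstruction.

\begin{theorem}\label{thm:elliptic}
Let $X\to\bP^1_k$ be a relatively minimal elliptic surface with a section and at least one multiplicative fiber. The following are equivalent.
\begin{enumerate}
\item $\rH^2(X,W\cO_X)$ is killed by a power of $p$.
\item $X$ contains a Zariski dense entire curve.
\item $X$ contains a moving entire curve.
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove Artin's conjecture for $\sigma_0=10$. The curves that we construct are transcendental, and we do not know whether the general supersingular K3 surface is uniruled. Theorem \ref{thm:main} does show that any obstruction to its uniruledness must distinguish rational curves from entire curves.
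\end{remark}

Our construction is closest to that of Zou. He starts with an elliptic fibration having a section, and with its one-parameter family of Tate--Shafarevich twists, studied by Artin \cite{Ar} and Bragg--Lieblich \cite{BL18}. The twists are killed by $p$, so multiplication by $p$ maps them to the original surface, and their smooth rational multisections map to moving rational curves. When $\sigma_0=10$ no fibration has a section, and the surface is not $p$ times any twist.

We keep Zou's two ingredients, a smooth rational multisection $C$ and the fact that the Brauer group is killed by $p$. However, we twist the curve instead of the surface. We cut $C$ along a small circle near a multiplicative fiber and reglue it by a translation coming from the Tate uniformization. A version of the semiregularity argument (cf.\ \cite{Bl}) shows that the obstruction to deforming $C$ in this way is a class in the formal Brauer group. We take the translation to be a $p$th power, so that this class vanishes on a supersingular surface. The translation extends over the inside of the circle except at one point, which becomes the point at infinity of the entire curve.

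Over the complex numbers, transcendental sections of elliptic fibrations were used by Buzzard and Lu to dominate elliptic K3 surfaces by $\mathbf C^2$ \cite{BuLu}. Nonarchimedean entire curves are much scarcer. For example, Cherry showed that abelian varieties contain none \cite{Ch}. For algebraic curves Theorem \ref{thm:obstruction} is a case of the known vanishing, up to torsion, of the top Witt vector cohomology of a uniruled variety; see \cite[\S4]{PZ}.

\subsection*{Summary of this paper}
In \S\ref{sec:witt} we prove a Liouville theorem for de Rham--Witt forms and deduce Theorem \ref{thm:obstruction}. In \S\ref{sec:elliptic} we construct entire curves in elliptic surfaces. In \S\ref{sec:K3} we apply the construction to K3 surfaces and finish the proofs of the other results above.

\section{Entire curves and de Rham--Witt forms}\label{sec:witt}

Our reference for the de Rham--Witt complex $W_n\Omega^\bullet_B$ of an $\bF_p$-algebra $B$ is \cite[I]{Il}. We use the operators $F$ and $V$, which satisfy $VF=p$, and the map $\underline p:W_{n-1}\Omega^i_B\to W_n\Omega^i_B$ given by lifting and multiplying by $p$. Let us call $B$ \emph{admissible} if it is a regular noetherian domain and $\Omega^1_{B/\bF_p}$ is free of rank $2$.

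\begin{lemma}\label{lem:exact}
If $B$ is admissible and $n\geq2$, then the sequence
\[
   0\to W_{n-1}\Omega^2_B\xrightarrow{\ \underline p\ }W_n\Omega^2_B\xrightarrow{F^{n-1}}\Omega^2_B
\]
is exact.
\end{lemma}
\begin{proof}
For a smooth $\bF_p$-algebra, the following hold in every degree $i$ \cite[I 3.4, 3.11]{Il}. The map $\underline p$ is injective, the kernel of $F^{n-1}$ on $W_n\Omega^i$ is $VW_{n-1}\Omega^i$, and $F^{n-1}\rd$ embeds $W_n\Omega^i/FW_{n+1}\Omega^i$ in $\Omega^{i+1}$. These statements pass to filtered colimits, so they hold for $B$ by Popescu's theorem \cite[07GC]{St}. As $\Omega^3_B=0$, the map $F$ is surjective in degree $2$. Therefore
\[
   VW_{n-1}\Omega^2_B=VFW_n\Omega^2_B=pW_n\Omega^2_B=\underline p\,W_{n-1}\Omega^2_B.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $B\to B'$ be a homomorphism of admissible rings.
\begin{enumerate}
\item If $\Omega^2_B\to\Omega^2_{B'}$ is injective, then so is $W_n\Omega^2_B\to W_n\Omega^2_{B'}$ for all $n$.
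\item If $B\to B'$ is a finite extension of fields, then the kernel of $W_n\Omega^2_B\to W_n\Omega^2_{B'}$ is killed by a power of $p$ which is independent of $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lem:exact} by induction. It applies to finite separable field extensions, so in the second claim we may assume that $(B')^{p^c}\subset B$ for some $c$. The $c$th power of the Frobenius endomorphism of $B$ then factors through $B'$. Let $\varphi$ be the endomorphism of $W_n\Omega^2_B$ induced by Frobenius. Its composite with the restriction to $W_{n-1}\Omega^2_B$ is $p^2F$. Applying $V$, we see that $\ker\varphi$ is killed by $p^3$. Hence $\ker\varphi^c$ is killed by $p^{3c}$.
\end{proof}

\begin{pg}
Let $u$ be the coordinate on $\bA^1_K$. For $m\geq0$ set
\[
   u_m=t^mu,\qquad A_m=k[u_m][[t]],\qquad M_m=\operatorname{Frac}A_m.
\]
Thus $A_m$ is the ring of analytic functions bounded by $1$ on the disc $\Delta_m=\{|u|\leq|t|^{-m}\}$, and $A_{m+1}\subset A_m$. The ring $A_m$ is regular of dimension $2$ and has the $p$-basis $t,u_m$. In particular it is excellent, and its localizations are admissible. We say that a form in $W_n\Omega^2_{M_m}$ is \emph{integral} if it comes from $W_n\Omega^2_{(A_m)_\fp}$ for every height one prime $\fp$ of $A_m$.
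\end{pg}

\begin{lemma}\label{lem:liouville}
Let $\eta_m\in W_n\Omega^2_{M_m}$ $(m\geq0)$ be integral forms such that $\eta_{m+1}$ maps to $\eta_m$ for all $m$. Then $\eta_m=0$ for all $m$.
\end{lemma}
\begin{proof}
Suppose that $n=1$. Then $\eta_m=g\,\rd t\wedge\rd u$ for some $g$ which is independent of $m$. As $\rd t\wedge\rd u=t^{-m}\rd t\wedge\rd u_m$ and $A_m$ is normal, integrality says that $g\in t^mA_m\subset t^mA_0$. This holds for all $m$, so $g=0$.

In general, the case $n=1$ shows that $F^{n-1}\eta_m=0$. By Lemma \ref{lem:exact} we have $\eta_m=\underline p\,\eta'_m$ for unique, hence compatible, forms $\eta'_m$. The same lemma applied to the rings $(A_m)_\fp$ shows that the $\eta'_m$ are integral. They vanish by induction.
\end{proof}

Now let $f$ be a moving entire curve in a smooth projective surface $X$. As $X$ is projective, the restriction of $f$ to $\Delta_m$ is given by a morphism of schemes $\Spec A_m[1/t]\to X$. This morphism is dominant by the identity theorem, so we obtain compatible embeddings $k(X)\subset M_m$.

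\begin{lemma}\label{lem:valuation}
For some $m$ and some irreducible curve $C\subset X$, the field $M_m$ embeds over $k(X)$ into a finite extension of the completion of $k(X)$ along $C$.
\end{lemma}
\begin{proof}
Let $Y_m\to\Spec A_m$ be the normalization of the closure of the graph of $\Spec A_m[1/t]\to X$. It is proper and birational. By Zariski's connectedness theorem the divisor $\{t=0\}\subset Y_m$ is connected. It is of finite type over $k$ and of dimension $1$.

Suppose that for every $m$ this divisor maps to a single point of $X$. This point is the specialization of the image of every point of $\Delta_m$, and in particular it does not depend on $m$. The coordinate functions of an affine neighborhood of the point then pull back to bounded entire functions. These are constant, which is a contradiction.

So for some $m$ a component $Z$ of the divisor dominates a curve $C\subset X$. The discrete valuation ring $\cO_{Y_m,Z}$ dominates $\cO_{X,C}$, and the residue field extension $k(Z)/k(C)$ is finite. The extension of completed fraction fields is therefore finite.
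\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Let $\omega\in\rH^0(X,W_n\Omega^2_X)$. By the valuative criterion, $\Spec M_m\to X$ extends to $\Spec (A_m)_\fp$ for every height one prime $\fp$. The pullbacks of $\omega$ to the fields $M_m$ are therefore integral, and they vanish by Lemma \ref{lem:liouville}.

Let $E$ be the completion of $k(X)$ in Lemma \ref{lem:valuation}, and let $E'\supset M_m$ be the finite extension of $E$ found there. Then $\omega$ is in the kernel of
\[
   \rH^0(X,W_n\Omega^2_X)\to W_n\Omega^2_E\to W_n\Omega^2_{E'}.
\]
A $p$-basis of $\cO_{X,C}$ remains a $p$-basis of its completion. So the first map is injective, by Lemma \ref{lem:kernel}(1) applied to small affine open subsets of $X$. By Lemma \ref{lem:kernel}(2) there is now an integer $c$ such that $p^c$ kills $\rH^0(X,W_n\Omega^2_X)$ for every $n$.

Ekedahl's duality theorem \cite{Ek} gives a perfect pairing
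\[
   \rH^0(X,W_n\Omega^2_X)\times\rH^2(X,W_n\cO_X)\to W_n(k).
\]
Thus $p^c$ kills each $\rH^2(X,W_n\cO_X)$, and hence their inverse limit $\rH^2(X,W\cO_X)$.
\end{proof}

\section{Entire curves in elliptic surfaces}\label{sec:elliptic}

Let $X$ be a smooth projective surface over $k$ with $\rH^1(X,\cO_X)=0$, and put $p_g=\dim\rH^2(X,\cO_X)$. If $A$ is an artinian local $k$-algebra with maximal ideal $\fm$ and residue field $k$, we set
\[
   \Brhat_X(A)=\rH^2(X,1+\fm\otimes\cO_X).
\]
This functor is the \emph{formal Brauer group} of $X$. It is a smooth formal group with Cartier module $\rH^2(X,W\cO_X)$ \cite[II]{AM}. In particular, it is killed by a given power of $p$ if and only if $\rH^2(X,W\cO_X)$ is. This section is devoted to the following result, in which the fibration need not have a section.

\begin{theorem}\label{thm:construction}
Suppose that
\begin{enumerate}
\item $X$ has an elliptic fibration $\pi:X\to\bP^1$ with a reduced fiber of type $\mathrm I_\nu$, $\nu\geq1$,
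\item there is a smooth rational curve $C\subset X$, finite and separable over $\bP^1$, with $C^2=-1-p_g$, and
\item $\Brhat_X$ is killed by a power of $p$.
\end{enumerate}
Then $X$ contains a Zariski dense entire curve. Moreover, the conclusion of Theorem \ref{thm:cover} holds for all but finitely many $y\in C(k)$.
\end{theorem}

Choose a coordinate $x$ on $\bP^1$ such that the given fiber lies over $x=0$. Choose a point $y_0\in C$ in this fiber and a coordinate $w$ on $C\simeq\bP^1$ vanishing at $y_0$. For a ring $B$ over $\bP^1$ we write $X_B=X\times_{\bP^1}\Spec B$.

\begin{pg}[The Tate uniformization]\label{pg:tate}
By Hensel's lemma $X_{k[[x]]}$ has a section. It is therefore the minimal regular model of a Tate curve, with parameter $q\in k[[x]]$ of order $\nu$. The identity component $J$ of its smooth locus is a group scheme over $k[[x]]$ which acts on $X_{k[[x]]}$ \cite[IV 1.6]{DR}. The generic fiber of $J$ is the Jacobian of $X_{k((x))}$, acting by translation.

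Tate's series define a homomorphism $z\mapsto[z]$ in two compatible senses (see \cite{Ta} and \cite[VII]{DR}). First, they give an isomorphism of formal groups $\widehat\bG_m\simeq\widehat J$ over $k[[x]]$. Second, over the open disc $|x|<1$ they give a surjective \'etale homomorphism of analytic groups $\bG_m^{\an}\to J^{\an}$. On a fiber with $x\neq0$ its kernel is $q(x)^{\bZ}$.

We write $v$ for the generator of the Lie algebra of $J$ corresponding to $z\,\partial/\partial z$. We regard $v$ both as a vector field on $X_{k[[x]]}$ and as a basis of $\rH^1(X_{k((x))},\cO)$.
\end{pg}

\begin{pg}[The formal Brauer group]
Let $A=R/t^n$ and $\fm=tA$. For a ring $B$ which is flat over $\bP^1$, put
\[
   P(B)=\rH^1(X_B,1+\fm\otimes\cO)=\ker\bigl(\Pic(X_{B\otimes A})\to\Pic(X_B)\bigr).
\]
The powers of $\fm$ filter this group, with graded pieces $\rH^1(X_B,\cO)$, and the corresponding $\rH^2$ vanishes. The Mayer--Vietoris sequence gives
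\begin{equation}\label{eq:Br}
   \Brhat_X(A)=\frac{P(k((x)))}{P(k[x^{-1}])+P(k[[x]])}.
\end{equation}
More precisely, it gives this formula with $\cO_{\bP^1,0}$ and $k(x)$ in place of their completions. Completing does not change the cohomology of the two-term complex, because on graded pieces both versions compute $\rH^*(\bP^1,\mathrm R^1\pi_*\cO_X)$. We also note that, as $\rH^1(X,\cO_X)=0$, the natural map
\begin{equation}\label{eq:inj}
   t^{n-1}\rH^2(X,\cO_X)\to\Brhat_X(A)
\end{equation}
is injective for $n\geq2$.

Define a $k$-linear map
\[
   \beta:k((w))\to\rH^1(\bP^1,\mathrm R^1\pi_*\cO_X)=\rH^2(X,\cO_X)
\]
by sending $a$ to the class of $\Tr_{k((w))/k((x))}(a)\,v$. As $C$ is separable over $\bP^1$, the map $\beta$ is surjective.
\end{pg}

\begin{definition}
Let $A=R/t^n$ and $g\in1+tA((w))$. A \emph{reglued curve} over $A$ with \emph{clutching function} $g$ is a pair of $k$-morphisms
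\[
   \gamma_\infty:\Spec A[w^{-1}]\to X,\qquad\gamma_0:\Spec A[[w]]\to X
\]
which modulo $t$ are induced by the inclusion of $C$, and which satisfy
\[
   \gamma_\infty=[g]\cdot\gamma_0\quad\text{on }\Spec A((w)).
\]
\end{definition}

The last equation makes sense because $\gamma_0^*x$ lies in the maximal ideal of $A[[w]]$, so that $\gamma_0$ factors through $X_{k[[x]]}$. The next lemma is the basic constraint on a clutching function.

\begin{lemma}\label{lem:trace}
Let $(\gamma_\infty,\gamma_0)$ be a reglued curve over $A=R/t^n$ with clutching function $g$, where $n\geq 2$. There is a group homomorphism $\tau:1+tA((w))\to\Brhat_X(A)$ such that
\begin{enumerate}
\item $\tau(1+t^{n-1}a)=t^{n-1}\beta(a)$ for all $a\in k((w))$, and
\item $\tau(g)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Translation preserves $\pi$. Thus the expansion of $\gamma_\infty^*x\in k(w)\otimes A$ at $y_0$ equals $\gamma_0^*x$, and has no pole. So $\pi\gamma_\infty$ and $\pi\gamma_0$ come from a single $A$-morphism $\phi:C_A\to\bP^1_A$. This morphism deforms $\pi|_C$, so it is finite and flat. In particular it makes $A((w))$ into a finite free $A((x))$-algebra.

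For $h\in1+tA((w))$, regard $[h]$ as a line bundle on $X_{A((x))}\otimes_{A((x))}A((w))$. It is trivial modulo $t$, so its norm $\Nm[h]$ lies in $P(k((x)))$. Let $\tau(h)$ be the class of $\Nm[h]$ in \eqref{eq:Br}. On line bundles which are trivial modulo $t^{n-1}$ the norm is the trace map on $\rH^1(\cO)$. This gives (1).

For (2) we construct two deformations of the divisor $C$. The preimage of $\Spec A[x^{-1}]$ under $\phi$ does not contain $y_0$, and $\gamma_\infty$ maps it to $X_{A[x^{-1}]}$. The preimage of $\Spec A[[x]]$ is the disjoint union of the schemes $\Spec(\widehat\cO_{C,y}\otimes A)$ for the points $y\in C$ above $0$. We map it to $X_{A[[x]]}$ using $\gamma_0$ for $y=y_0$ and $\gamma_\infty$ for $y\neq y_0$. Both maps have $A$-flat source and reduce modulo $t$ to the inclusion of $C$. They are therefore closed immersions onto Cartier divisors $D_\infty$ and $D_0$, and
\[
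   \cO(D_\infty-C_A)\in P(k[x^{-1}]),\qquad\cO(D_0-C_A)\in P(k[[x]]).
\]
Over $A((x))$ the divisors $D_\infty$ and $D_0$ differ only in their components belonging to $y_0$. These components are the norms of the graphs of $[g]\cdot\gamma_0$ and of $\gamma_0$, and the difference of these graphs has class $[g]$. Hence $\Nm[g]=\cO(D_\infty-D_0)$, which is zero in \eqref{eq:Br}.
\end{proof}

The bundle $T=T_X|_C$ governs the deformations of the inclusion of $C$. Consider the map
\[
   \alpha:k((w))\to\rH^1(C,T)=\frac{T\otimes k((w))}{\rH^0(C\setminus y_0,T)+T\otimes k[[w]]}
\]
that sends $a$ to the class of $av$.

\begin{lemma}\label{lem:alpha}
The map $\alpha$ is surjective, and $\ker\alpha=\ker\beta$.
\end{lemma}
\begin{proof}
If $\alpha(a)=0$, then writing $av$ as a coboundary gives a reglued curve over $R/t^2$ with clutching function $1+ta$. By Lemma \ref{lem:trace} we get $\beta(a)=0$. Thus $\ker\alpha\subset\ker\beta$. As $\beta$ is surjective, $\ker\beta$ has codimension $p_g$. On the other hand, the normal bundle of $C\simeq\bP^1$ has degree $-1-p_g$ and $\rH^1(C,T_C)=0$, so $\rH^1(C,T)$ has dimension $p_g$. Both claims follow.
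\end{proof}

Let $\Theta(w)\in k[[w]]$ be the restriction of $q$ to $C$, and let $e\geq1$ be its order of vanishing. Fix a power $N$ of $p$ which kills $\Brhat_X$ and satisfies $N>e$.

\begin{proposition}\label{prop:formal}
There is a compatible system of reglued curves over the rings $R/t^n$, constant modulo $t^N$, whose clutching function is $h^N$, where
\[
   h=\frac{\Theta(w-t)}{\gamma_0^*q}.
\]
\end{proposition}
\begin{proof}
The numerator and denominator of $h$ both reduce to $\Theta(w)$ modulo $t$. Hence $h\equiv1$ modulo $t$ and $h^N\equiv1$ modulo $t^N$. For $n\leq N$ we may therefore use the constant deformation of $C$.

Suppose that we have a solution over $R/t^n$, with $n\geq N$. As $X$ is smooth and the sources are affine, we may lift $\gamma_\infty$ and $\gamma_0$ to $R/t^{n+1}$. The resulting function $h^N$ does not depend on the lifts, because $N$ is a positive power of $p$. The morphisms $\gamma_\infty$ and $[h^N]\cdot\gamma_0$ differ by $t^n\xi$ for some $\xi\in T\otimes k((w))$, and changing the lifts changes $\xi$ by an arbitrary coboundary.

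As $\alpha$ is surjective, we may choose the lifts so that $\xi=av$ for some $a\in k((w))$. They then form a reglued curve with clutching function $h^N(1+t^na)$. By Lemma \ref{lem:trace} and the choice of $N$ we have
\[
   0=\tau\bigl(h^N(1+t^na)\bigr)=N\tau(h)+t^n\beta(a)=t^n\beta(a).
\]
So $\beta(a)=0$ by the injectivity of \eqref{eq:inj}, and $\alpha(a)=0$ by Lemma \ref{lem:alpha}. Thus $\xi$ is a coboundary, and another change of the lifts makes $\xi=0$.
\end{proof}

As $X$ is projective, passing to the limit gives morphisms
\[
   \gamma_\infty:\Spec k[w^{-1}][[t]]\to X,\qquad\gamma_0:\Spec k[[w,t]]\to X
\]
such that $\gamma_\infty=[h^N]\cdot\gamma_0$ on $\Spec k((w))[[t]]$. We use the same names for the induced analytic maps on the closed disc $\{|w|\geq1\}\subset\bP^{1,\an}_K$ and on the open disc $\{|w|<1\}$. Put $Q=\gamma_0^*q\in k[[w,t]]$. We have $Q\equiv\Theta(w)$ modulo $t^N$ and $N>e$, so
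\begin{equation}\label{eq:q0}
   q_0:=Q|_{w=t}\quad\text{satisfies}\quad|q_0|=|t|^e\neq0.
\end{equation}
The series $\Theta(w-t)$ is $(w-t)^e$ times a unit of $k[[w,t]]$. Using the analytic uniformization of \ref{pg:tate}, we may therefore define an analytic map
\begin{equation}\label{eq:f}
   f=[\Theta(w-t)^N]\cdot\gamma_0\ :\ \{|w|<1,\ w\neq t\}\to X_K^{\an}.
\end{equation}

\begin{lemma}\label{lem:glue}
The map $f$ extends to an analytic map $\bP^{1,\an}_K\setminus\{t\}\to X_K^{\an}$ which equals $\gamma_\infty$ on $\{|w|\geq1\}$.
\end{lemma}
\begin{proof}
Put $s=t/w^e$ and $S=k[[w,s]]$, so that
\[
   k[[w,t]]\subset S\subset k((w))[[t]].
\]
The elements of $S$ are analytic functions on the annulus $\mathcal A=\{|t|^{1/e}<|w|<1\}$. Both $\Theta(w-t)$ and $Q$ lie in $\Theta(w)+tk[[w,t]]$, which is contained in $\Theta(w)(1+sS)$. Thus $h\in1+sS$, and $[h^N]\cdot\gamma_0$ is a morphism $\gamma:\Spec S\to X$. Over $k((w))[[t]]$ it agrees with $\gamma_\infty$. On $\mathcal A$ it agrees with $f$, because $Q$ has no zeros there and $[Q]$ is the identity.

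Embed $X$ in a projective space so that $y_0$ lies in the standard affine chart, and let $\zeta$ be one of the affine coordinates. Then $\gamma^*\zeta\in S$. The function $\gamma_\infty^*\zeta$ is meromorphic on the closed disc $\{|w|\geq1\}$. By the Weierstrass preparation theorem there is a nonzero polynomial $G\in K[w^{-1}]$ such that $b=G\,\gamma_\infty^*\zeta$ lies in the Tate algebra $K\langle w^{-1}\rangle$. We have
\[
   b=G\,\gamma^*\zeta\quad\text{in }k((w))((t)).
\]
Collecting the powers of $w$ shows that the power series $b$ is the Laurent expansion of the analytic function $G\,\gamma^*\zeta$ on $\mathcal A$. So $b$ converges on $\{|w|>|t|^{1/e}\}$, and $b/G$ agrees with $f^*\zeta$ on $\mathcal A$.

The open sets $\{|w|>|t|^{1/e}\}$ and $\{|w|<1,\ w\neq t\}$ form an admissible cover of $\bP^{1,\an}_K\setminus\{t\}$ with intersection $\mathcal A$. Hence the coordinates of $f$ extend to meromorphic functions on $\bP^{1,\an}_K\setminus\{t\}$. A meromorphic map from a smooth analytic curve to a projective variety is a morphism, so this proves the lemma.
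\end{proof}

As $\bP^1_K\setminus\{t\}\simeq\bA^1_K$, we have constructed an entire curve. It remains to see that it has an essential singularity at $w=t$.

\begin{lemma}\label{lem:dense}
The entire curve $f$ is Zariski dense.
\end{lemma}
\begin{proof}
The map $\pi f$ is nonconstant, and it extends across $w=t$ because it equals $\pi\gamma_0$ near that point. Suppose that the image of $f$ lies in a curve $Z\subset X_K$. We may take $Z$ to be integral, and it is then finite over $\bP^1_K$. Near $w=t$ the coordinate functions of $f$ satisfy monic equations with analytic coefficients, so they are bounded. Thus $f$ extends across $w=t$.

By \eqref{eq:q0} the fiber through $\gamma_0(t)$ is smooth. Taking the difference of $f$ and $\gamma_0$, we find that $[\Theta(w-t)^N]$ extends to an analytic map from a small disc around $t$ to $J^{\an}$. Shrinking the disc, we may assume that $|Q|=|q_0|$ on it. On the part of $J(\overline K)$ where $|q|=|q_0|$, the function
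\[
   [z]\mapsto\log|z|\in\mathbf R/\bZ\log|q_0|
\]
is well defined and locally constant. It follows that $eN\log|w-t|$ is constant modulo $\bZ\log|q_0|$ for all $w\neq t$ in $\overline K$ sufficiently close to $t$. This is false, because the value group of $\overline K$ is dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:construction}]
The first claim is Lemma \ref{lem:dense}. For the second, note that each $\lambda\in L$ with $0<|\lambda|<1$ gives a continuous embedding $K\to L$ with $t\mapsto\lambda$. Let $f_\lambda$ be the resulting entire curve over $L$.

As $f$ is Zariski dense, $\gamma_\infty^{-1}(C)$ is a divisor in $\Spec k[w^{-1}][[t]]$. It is the sum of a positive multiple of $\{t=0\}=C\setminus y_0$ and a divisor meeting $\{t=0\}$ in finitely many points. Let $y\in C\setminus y_0$ be any other closed point, and let $w_y$ be a local coordinate on $C$ at $y$. Choose local coordinates $\zeta_1,\zeta_2$ on $X$ at $y$ such that $C=\{\zeta_2=0\}$ and $\zeta_1|_C=w_y$. The map
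\[
   \gamma_\infty^*:k[[\zeta_1,\zeta_2]]\to k[[w_y,t]]
\]
sends $\zeta_1$ to $w_y$ modulo $t$, and sends $\zeta_2$ to a unit times a positive power of $t$. It is therefore finite, and it is injective by a dimension count.

Consequently, every local $k$-homomorphism from $k[[\zeta_1,\zeta_2]]$ to the valuation ring of $L$ extends to a local homomorphism on $k[[w_y,t]]$. Let $\lambda$ be the image of $t$. The corresponding point of $X(L)$ lies on $f_\lambda$ if $\lambda\neq0$, and on the rational curve $C$ if $\lambda=0$.
\end{proof}

\section{Entire curves in K3 surfaces}\label{sec:K3}

Let $X$ be a supersingular K3 surface. Then $\Brhat_X\simeq\widehat\bG_a$ is killed by $p$, and every smooth rational curve on $X$ has self-intersection $-2=-1-p_g$. To apply Theorem \ref{thm:construction} we need only a multiplicative fiber and a separable smooth rational multisection. We will see that these can fail to exist only when $X$ is already known to be unirational.

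\begin{pg}\label{pg:known}
We use the following results about a supersingular K3 surface $X$.
\begin{enumerate}
\item If $p=2$, or if $X$ has a quasi-elliptic fibration, then $X$ is unirational \cite{RS78}, \cite[\S2]{RS81}.
\item If $\sigma_0\leq9$, then $X$ is unirational \cite[Theorem A]{Zou}. The same holds if $\sigma_0=10$ and $X$ has an elliptic fibration whose geometric generic fiber is supersingular \cite[Theorem B]{Zou}.
\item If $p$ is odd and $\sigma_0=10$, then no genus one fibration on $X$ has a section, and each has a smooth rational multisection of degree $p$ \cite[Propositions 2.5 and 2.7]{Zou}.
\item If $p$ is odd, then every automorphism of $X$ acts on $\rH^0(X,\Omega^2_X)$ by a root of unity of order dividing $p^{\sigma_0}+1$ \cite[Theorem 2.1]{Ny}.
\end{enumerate}
\end{pg}

The analysis of the singular fibers in the next proof is parallel to that in \cite[\S2.2]{Zou}.

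\begin{proposition}\label{prop:dichotomy}
A supersingular K3 surface is unirational or satisfies the hypotheses of Theorem \ref{thm:construction}.
\end{proposition}
\begin{proof}
Suppose that $X$ is not unirational. As its Picard number is at least $5$, it has a genus one fibration $\pi:X\to\bP^1$. By \ref{pg:known}(1) and (2), $p$ is odd, $\sigma_0=10$, and $\pi$ is elliptic with ordinary generic fiber. The fibration has no multiple fibers. Its Jacobian $Y\to\bP^1$ is a K3 surface with the same Picard number and the same types of fibers \cite[Ch.~11]{Hu}. By \ref{pg:known}(3) the Artin invariant of $Y$ is at most $9$, so $Y$ is unirational.

Let $C\subset X$ be a smooth rational multisection of degree $p$. If $C$ were inseparable over $\bP^1$, then $k(C)=k(x^{1/p})$. As $X$ and $Y$ become birational after base change to $C$, we would have $k(X)\subset k(Y)^{1/p}$, and $X$ would be unirational. So $C$ is separable over $\bP^1$.

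It remains to find a multiplicative fiber. The intersection form on $\Pic(X)\otimes\bF_p$ has rank $22-2\sigma_0=2$. Every nonreduced fiber contains a configuration of type $D_4$, whose Gram matrix has rank $4$ modulo $p$. So all singular fibers are of type $\mathrm I_\nu$, $\mathrm{II}$, $\mathrm{III}$ or $\mathrm{IV}$. There is at least one, as $X$ has Euler number $24$.

Suppose that none is of type $\mathrm I_\nu$. Then the $j$-invariant has no poles, so it is constant. If $j\neq0,1728$, then the generic fiber of $Y$ is a quadratic twist of a constant curve, and all singular fibers are of type $\mathrm I_0^*$. This has been excluded. So $j=0$ or $j=1728$, and $p\geq5$ because the generic fiber is ordinary.

If $j=1728$, then there are eight fibers of type $\mathrm{III}$. They contain eight disjoint $(-2)$-curves, whose Gram matrix has rank $8$ modulo $p$. This is impossible. If $j=0$, then $p\equiv1\pmod 3$ because the generic fiber is ordinary. The automorphism of order $3$ of the generic fiber of $Y$ acts on $\rH^0(Y,\Omega^2_Y)$ by a primitive cube root of unity. This contradicts \ref{pg:known}(4).
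\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $X$ has finite height, then $\rH^2(X,W\cO_X)$ is a nonzero free $W(k)$-module \cite{AM}. By Theorem \ref{thm:obstruction}, every entire curve lies in an integral curve defined over $k$. It lifts to the normalization of this curve. A smooth projective curve of positive genus contains no entire curve \cite[Theorem 4.5.1]{Be}, so this proves (1).

Suppose that $X$ is supersingular. By Proposition \ref{prop:dichotomy} and Theorem \ref{thm:construction}, we may assume that there is a dominant rational map $\bA^2\dashrightarrow X$. The entire function $\sum_{n\geq0}t^{n^2}u^n$ grows faster than any polynomial, so it is transcendental over $K(u)$ and its graph is Zariski dense in $\bA^2_K$. The induced meromorphic map $\bA^{1,\an}_K\dashrightarrow X_K^{\an}$ is a morphism, and is a Zariski dense entire curve.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cover}]
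Again we may assume that $X$ is unirational. There are then dense open subsets $U'\subset\bA^2$ and $U\subset X$ and a finite surjective morphism $U'\to U$. Every point of $U(L)$ lies on the image of a line, so any $y\in U(k)$ has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:elliptic}]
As the fibration has a section and a singular fiber, we have $\rH^1(X,\cO_X)=0$. A section is a smooth rational curve of self-intersection $-\chi(\cO_X)=-1-p_g$. Thus (1) implies (2) by Theorem \ref{thm:construction}. A Zariski dense entire curve is moving, so (2) implies (3). Finally, (3) implies (1) by Theorem \ref{thm:obstruction}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} M. Artin, \emph{Supersingular K3 surfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{7} (1974), 543--567.

\bibitem{AM} M. Artin and B. Mazur, \emph{Formal groups arising from algebraic varieties}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 87--131.

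\bibitem{Be} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{Bl} S. Bloch, \emph{Semi-regularity and de Rham cohomology}, Invent. Math. \textbf{17} (1972), 51--66.

\bibitem{Br} D. Bragg, \emph{On the logarithmic Hodge--de Rham spectral sequence for curves on K3 surfaces}, arXiv preprint, 2025.

\bibitem{BL18} D. Bragg and M. Lieblich, \emph{Twistor spaces for supersingular K3 surfaces}, arXiv:1804.07282.

\bibitem{BL22} D. Bragg and M. Lieblich, \emph{Perfect points on curves of genus one and consequences for supersingular K3 surfaces}, Compos. Math. \textbf{158} (2022).

\bibitem{BuLu} G. Buzzard and S. Lu, \emph{Algebraic surfaces holomorphically dominable by $\mathbf C^2$}, Invent. Math. \textbf{139} (2000), 617--659.

\bibitem{Ch} W. Cherry, \emph{Non-Archimedean analytic curves in abelian varieties}, Math. Ann. \textbf{300} (1994), 393--404.

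\bibitem{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Modular functions of one variable II, Lecture Notes in Math. 349, Springer, 1973, 143--316.

\bibitem{Ek} T. Ekedahl, \emph{On the multiplicative properties of the de Rham--Witt complex. I}, Ark. Mat. \textbf{22} (1984), 185--239.

\bibitem{Hu} D. Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge Univ. Press, 2016.

\bibitem{Il} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie cristalline}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{12} (1979), 501--661.

\bibitem{Li} C. Liedtke, \emph{Supersingular K3 surfaces are unirational}, Invent. Math. \textbf{200} (2015), 979--1014.

\bibitem{Ny} N. Nygaard, \emph{Higher de Rham--Witt complexes of supersingular K3 surfaces}, Compos. Math. \textbf{42} (1980), 245--271.

\bibitem{PZ} Zs. Patakfalvi and M. Zdanowicz, \emph{Ordinary varieties with trivial canonical bundle are not uniruled}, Math. Ann. \textbf{380} (2021); arXiv:2006.04692.

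\bibitem{PS} D. T. Pho and I. Shimada, \emph{Unirationality of certain supersingular K3 surfaces in characteristic 5}, Manuscripta Math. \textbf{121} (2006), 425--435.

\bibitem{RS78} A. Rudakov and I. Shafarevich, \emph{Supersingular K3 surfaces over fields of characteristic 2}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{42} (1978), 848--869.

\bibitem{RS81} A. Rudakov and I. Shafarevich, \emph{Surfaces of type K3 over fields of finite characteristic}, Current problems in mathematics 18, VINITI, 1981, 115--207.

\bibitem{Sh74} T. Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. \textbf{211} (1974), 233--236.

\bibitem{Sh77} T. Shioda, \emph{Some results on unirationality of algebraic surfaces}, Math. Ann. \textbf{230} (1977), 153--168.

\bibitem{St} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem{Ta} J. Tate, \emph{A review of non-Archimedean elliptic functions}, Elliptic curves, modular forms, and Fermat's last theorem, Int. Press, 1995, 162--184.

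\bibitem{Zou} H. Zou, \emph{Rational multisections and unirationality of supersingular K3 surfaces}, arXiv:2611.26115.

\end{thebibliography}

\end{document}
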